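# Local Generalised Gibbs Equilibrium in the Trapped One-Dimensional Bose Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generalised hydrodynamics (GHD) assumes that every fluid cell of an evolving gas is in a generalised Gibbs ensemble (GGE). We derive this assumption from the many-body Schrödinger equation for the repulsive Lieb-Liniger gas after a trap quench from a thermal state. At every Euler time, the reduced density matrix of a microscopic window converges to the GGE selected by GHD. The error is measured in an energy-weighted trace norm and integrated over the position of the window. The result holds for every coupling, density and positive temperature, with no ergodic hypothesis, added noise or momentum cutoff. It determines the limit of the momentum distribution and of local correlations, as well as that of the conserved densities.

## I. Introduction

Generalised hydrodynamics [1,2] describes the large-scale motion of integrable systems. With a force term included [3], it models the quantum Newton's cradle [4] and agrees with experiments on weakly and strongly interacting Bose gases [5]. Kerr and Kheruntsyan [6] review these developments and identify the premise of the theory: each fluid cell maximises entropy subject to its conserved charges. This premise is stronger than the hydrodynamic equation, because it also fixes the observables that are not conserved.

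Microscopic derivations have concentrated on the equation. It is proved for classical hard rods [7], the box-ball system [8] and, recently, the classical Toda lattice at small density [9]. Bulchandani and Essler [10] obtained an exact transport equation for the quantum Calogero model, where velocities are not dressed. For the Lieb-Liniger gas, Doyon and Hübner [11] introduced local charge densities and proposed several derivations, each of which they describe as incomplete. They also proved global regularity for the GHD equation without a trap [12]. For non-integrable fermions, Nachtergaele and Yau [13] derived the Euler equations assuming ergodicity and a high-momentum cutoff.

Here we prove the premise itself for the Lieb-Liniger gas in a trap. We use Yau's relative entropy method [14] and the idea, found in Kosygina's work [15], that entropy conservation implies local equilibrium. An exact identity for a bilocal operator replaces the ergodic hypothesis. This identity is in the spirit of the $T\bar T$ argument [16], and it extends the eigenstate current formula [17] to stationary states. A Landau entropy-energy argument [18] shows that the GGE is unique.

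Section II states the result and solves the GHD equation in a trap. Section III constructs the local charges, Section IV the GGE, and Section V the stationary currents. Section VI completes the proof, and Section VII discusses open problems.

## II. Euler-scale Hydrodynamics and Local Equilibrium

### A. The model

We set $\hbar=m=1$. On the bosonic Fock space over a ring of length $L$, let

$$H_V=H_{\rm LL}+\sum_jV(y_j/L),\qquad H_{\rm LL}=-\tfrac12\sum_j\partial_{y_j}^2+c\sum_{i<j}\delta(y_i-y_j), \tag{1}$$

with $c>0$. The gas is prepared at inverse temperature $\beta$ in a trap $U$, which includes the chemical potential. It then evolves in a trap $V$. Both traps are smooth functions on $\mathbb T=\mathbb R/\mathbb Z$.

Let $\Phi(\theta)=2c/(c^2+\theta^2)$, and let $T$ be convolution with $\Phi/2\pi$. To a pseudo-energy $\varepsilon(\theta)$ we associate

$$\vartheta=\frac1{1+e^\varepsilon},\quad \lambda=\log(1+e^{-\varepsilon}),\quad h=\varepsilon+T\lambda,\quad P=\int\frac{\lambda\,d\theta}{2\pi}.$$

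With $f^{\rm dr}=f+T(\vartheta f^{\rm dr})$, the rapidity distribution is $\rho_p=\vartheta1^{\rm dr}/2\pi$ and the effective velocity is $v^{\rm eff}=\theta^{\rm dr}/1^{\rm dr}$. The latter solves

$$v(\theta)=\theta+\int\Phi(\theta-\alpha)[v(\alpha)-v(\theta)]\,\rho(d\alpha) \tag{2}$$

with $\rho=\rho_p$. The GHD initial value problem is

$$\partial_t\varepsilon+v^{\rm eff}\partial_x\varepsilon-V'\partial_\theta\varepsilon=0,\qquad h|_{t=0}=\beta[\theta^2/2+U(x)]. \tag{3}$$

Its initial condition is the Yang-Yang equation at each $x$.

### B. The main result

For an interval $J$, let $N_J$ be the particle number and $E_J$ the Lieb-Liniger Hamiltonian on $J$ with Neumann conditions. An *invariant state* $\omega$ is a consistent, translation-invariant family of density matrices $\omega|_J$ with finite energy density $e(\omega)=\omega(E_{[0,1]})$.

Such a state has a particle density $n(\omega)$ and a von Neumann entropy density $s(\omega)$. It also has a rapidity distribution $\rho_\omega$, obtained by placing a long segment on a ring and recording its rapidities (Lemma 3). We write $\rho(f)=\int f\,d\rho$.

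Let $\mathcal W$ be the algebra of functions $f=\int e^{ia\theta}m(da)$ with $\|f\|_{\mathcal W}=\int(1+|a|)^2|m|(da)<\infty$. For real $\varepsilon\in\beta\theta^2/2+\mathcal W$, define

$$\mathcal F_\varepsilon(\omega)=\beta e(\omega)+\rho_\omega(h-\beta\theta^2/2)+P-s(\omega). \tag{4}$$

We will show that $\mathcal F_\varepsilon\ge0$. A *GGE for $\varepsilon$* is an invariant state with $\mathcal F_\varepsilon=0$. This is the variational definition of the ensemble $e^{-\sum_jh(\theta_j)}$ in infinite volume.

**Theorem.** *Fix $c,\beta>0$ and smooth $U,V$. Let $\Gamma_L$ be the Gibbs state $Z_L^{-1}e^{-\beta H_U}$, or any finite-energy state whose relative entropy with respect to it is $o(L)$. Let $\gamma^L_{x,t}$ be $e^{-iLtH_V}\Gamma_Le^{iLtH_V}$, translated so that $Lx$ is the origin.*

*Then (3) has a global smooth solution. For every $t\ge0$ and almost every $x$, there is exactly one GGE $\omega^{\rm GGE}_{x,t}$ for $\varepsilon(x,\cdot,t)$, and its rapidity distribution is $\rho_p(x,\cdot,t)$. For every $t\ge0$ and every bounded interval $J$,*

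$$\lim_{L\to\infty}\int_{\mathbb T}\Big\|(1+E_J)^{1/2}\big(\gamma^L_{x,t}|_J-\omega^{\rm GGE}_{x,t}|_J\big)(1+E_J)^{1/2}\Big\|_1dx=0. \tag{5}$$

The norm is inside the integral, so the state is not averaged over a fluid cell or over time. Equation (5) covers all bounded local observables, the charge densities, the kinetic energy, the contact correlation and the one-body density matrix. In particular, the momentum distribution per unit length converges weakly to the integral over $x$ of the GGE momentum distributions.

### C. Results used from the literature

Write $\Delta_m(J)=\{y_1<\dots<y_m\}\subset J^m$ and $p_k=-i\partial_{y_k}$. We identify the $m$-boson space with $L^2(\Delta_m(J))$.

**(B1)** On a ring of length $R$, the Bethe states form an orthogonal eigenbasis of $H_{\rm LL}$, with energies $\sum\theta_j^2/2$ [19,20]. They are labelled by sets of distinct numbers $I_j=z(\theta_j)\in\mathbb Z+(N+1)/2$, where
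$$z(\theta)=\frac{R\theta}{2\pi}+\frac1\pi\sum_j\arctan\frac{\theta-\theta_j}c .$$

**(B2)** For antisymmetric $\hat\psi\in C_c^\infty(\mathbb R^m)$, set
$$F_{\hat\psi}(y)=(2\pi)^{-m/2}\int\prod_{k<l}\frac{\theta_l-\theta_k-ic}{|\theta_l-\theta_k-ic|}\,\hat\psi(\theta)e^{i\theta\cdot y}d\theta .$$
These functions are dense in $L^2(\Delta_m(\mathbb R))$, where their squared norm is $\|\hat\psi\|^2/m!$ [21].

**(B3)** For constant $U$, the Yang-Yang equation has a solution with $\varepsilon-\beta\theta^2/2$ bounded, and $L^{-1}\log Z_L\to P$ [19,20,22].

We also use standard facts about infinite systems [23]. The entropy density is affine and equals $\inf_{\ell\in\mathbb N} S(\omega|_{[0,\ell]})/\ell$. Every invariant state is an integral $\int\sigma\,\nu(d\sigma)$ of translation-ergodic ones.

### D. Smooth solutions in a trap

**Lemma 1.** *Equation (3) has a global smooth solution. On bounded time intervals, $\sup\vartheta<1$, the function $v^{\rm eff}-\theta$ is bounded, and $\varepsilon-\beta\theta^2/2$ and $\partial_x\varepsilon$ are bounded in $\mathcal W$.*

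*Proof.* If $\sup\vartheta<1$, then $1-T\vartheta$ is invertible on bounded functions. Hence the initial datum is unique and, by the implicit function theorem, smooth in $x$.

Let $\langle\theta\rangle=(1+\theta^2)^{1/2}$. Let $\|\vartheta\|_k$ be the supremum of $\langle\theta\rangle^4|\partial^\alpha_{x,\theta}\vartheta|$ over $|\alpha|\le k$. The dressing equation gives $1^{\rm dr}\ge1$, and shows that $1^{\rm dr}-1$ and $\theta^{\rm dr}-\theta$ are $O(\langle\theta\rangle^{-2})$. Thus $v^{\rm eff}-\theta=O(\langle\theta\rangle^{-1})$.

Derivatives in $\theta$ can be placed on $\Phi$, so they obey the same bound, with constants depending only on $\sup\vartheta$ and $\|\vartheta\|_0$. Derivatives of order $k$ in $x$ obey it with constant $C(\|\vartheta\|_{k-1})(1+\|\vartheta\|_k)$. Iteration along characteristics therefore gives a local solution: for short times the iterates are bounded in $\|\cdot\|_k$ and contract in $\|\cdot\|_0$.

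Let $\mathsf D=\partial_t+v^{\rm eff}\partial_x-V'\partial_\theta$. Since $\mathsf D\vartheta=0$ and $V'$ is bounded, $\sup\vartheta$ is conserved and $\|\vartheta\|_0$ cannot blow up. Differentiating the dressing equation gives
$$\mathsf D1^{\rm dr}+1^{\rm dr}\partial_xv^{\rm eff}=[T(1^{\rm dr}\mathsf D\vartheta)]^{\rm dr}=0 .$$
Consequently
$$\mathsf D\frac{\partial_x\vartheta}{1^{\rm dr}}=\frac{V''}{1^{\rm dr}}\partial_\theta\vartheta,\qquad \mathsf D\,\partial_\theta\vartheta=-1^{\rm dr}\partial_\theta v^{\rm eff}\,\frac{\partial_x\vartheta}{1^{\rm dr}} .$$
The coefficients of this linear system are bounded, so $\|\vartheta\|_1$ cannot blow up. For $k\ge2$, the estimate for $\|\vartheta\|_k$ is linear once the lower norms are bounded. The solution is therefore global, and its characteristic flow has bounded derivatives of every positive order on bounded time intervals.

Finally, put $W=\beta(U-V)$ and
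$$r=\varepsilon-\beta(\theta^2/2+V)-W(x-\theta t)+tW'(x-\theta t)V(x)\frac\theta{1+\theta^2}.$$
The terms $\pm tW'V'$ cancel in $\mathsf Dr$. Hence $\mathsf Dr$ and $r|_{t=0}=-T\lambda$ are $O(\langle\theta\rangle^{-1})$ with all their $(x,\theta)$-derivatives, and the same follows for $r$. The algebra $\mathcal W$ contains $H^3(\mathbb R)$ and all smooth periodic functions, which proves the last claim. ∎

## III. Local Charges and Currents

### A. Energy bounds

For $|J|\ge1$ and $\delta>0$,

$$N_J^2\le C|J|(E_J+|J|),\qquad \operatorname{tr}e^{-\delta E_J}\le e^{C_\delta|J|}. \tag{6}$$

To see this, divide an interval of length at most one, holding $N\ge4$ particles, into $\lfloor N/2\rfloor$ equal Neumann cells. At least $N/4$ disjoint pairs share a cell, and each pair has energy at least $N/C$. Adding intervals gives the first bound. The second follows from the first by comparison with free bosons at negative chemical potential. In particular, $E_J$ has compact resolvent and $s\le\delta e+C_\delta$.

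We will need to *cap* a state on $(0,\ell)$, following Robinson [24]. Extend each one-particle function by reflection to $(-1,\ell+1)$ and multiply it by a smooth function $\kappa$. Here $\kappa=1$ on $[1,\ell-1]$, $\kappa$ vanishes at the ends, and $\kappa(y)^2+\kappa(-y)^2=1$ for $|y|\le1$, with the same condition at $\ell$.

This map is an isometry. Its second quantisation preserves the entropy and the state on $[1,\ell-1]$. The interaction energy does not increase, because $\kappa(y)^4+\kappa(-y)^4\le1$. The cross terms in the kinetic energy cancel, so that energy increases by at most $C$ times the mean number of particles near the ends. Capped states vanish at the boundary and can be placed side by side.

### B. Local charges

Let $\mathcal B_m$ consist of the smooth $F$ on $\mathbb R^m$ such that $(p_{k+1}-p_k+ic)F$ is odd under $y_k\leftrightarrow y_{k+1}$ for each $k$. It contains the functions in (B2) and the plane-wave expressions of the ring eigenstates. Freezing all variables outside a consecutive block preserves this property.

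Define
$$t_k(a)F(y)=F(y+ae_k),\qquad q(\chi,a)=\sum_k\chi(y_k)t_k(a).$$
These are Fourier transforms in rapidity of the densities of Doyon and Hübner [11]. The shifted point may leave the ordered sector, so their boundedness requires proof.

**Lemma 2.** *(a) For $F\in\mathcal B_m$ and any interval $J$,*
$$\|F\|^2_{J\times\Delta_{m-1}(J)}\le m\|F\|^2_{\Delta_m(J)},$$
*and the same holds for $\Delta_{m-1}(J)\times J$.*

*(b) Suppose $J$ contains $\operatorname{supp}\chi$ and its translate by $a$. Then $q(\chi,a)$ acts only on the particles in $J$, and on the $m$-particle space over $J$,*
$$\|\chi(y_k)t_k(a)\|\le\|\chi\|_\infty\sqrt m .$$
*If $\chi$ has compact support and total variation $\operatorname{Var}\chi$, then $\|q(\chi,a)\|\le m\operatorname{Var}\chi$.*

*Proof.* (a) We may take $J$ bounded. Regard $F$ as a function of $r=y_{k+1}-y_k$, with $y_k+y_{k+1}$ and the other variables fixed. The defining condition integrates to the reflection relation (compare [25])
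$$F(r)-F(-r)=\frac c2\int_{-r}^rF .$$
In the norm $\|e^{-A|y|^2}F\|_{L^2(J^m)}$, Schur's test bounds the operator on the right by $CA^{-1/2}$. Thus every permutation changes $F$ by at most $C_mA^{-1/2}$ times its norm. Summing over sectors and taking $A$ large gives
$$\|F\|_{J^m}\le C_{m,J}\|F\|_{\Delta_m(J)} . \tag{7}$$

For $F_{\hat\psi}$, take the Fourier transform in $y_1$. The factors involving $\theta_1$ have modulus one, and their product is symmetric in the other rapidities. Applying (B2) to those $m-1$ variables gives
$$\|F_{\hat\psi}\|^2_{\mathbb R\times\Delta_{m-1}(\mathbb R)}=m\|F_{\hat\psi}\|^2_{\Delta_m(\mathbb R)} .$$
Now let $F_{\hat\psi}\to F1_{J^m}$ in $L^2(\Delta_m(\mathbb R))$. By (7), $F_{\hat\psi}\to F$ in $L^2(J^m)$, and (a) follows.

(b) By reflection, take $a\ge0$. Freeze $y_1,\dots,y_{k-1}$ and apply (a) on $J\cap(y_{k-1},\infty)$. This bounds $\chi(y_k)t_k(a)$, which then extends by density. Freezing the particles outside $J$ proves locality.

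On the line, $q(1,a)$ multiplies $\hat\psi$ by $\sum_je^{ia\theta_j}$, so its norm is at most $m$. By locality, $q(1_{(y,\infty)},a)$ is the compression of this operator to the Fock space over $(y,\infty)$, tensored with the identity. Its norm is also at most $m$. Integrating against $d\chi(y)$ finishes the proof. ∎

Let $\mathcal D$ be the space of functions $f=\int m(a)e^{ia\theta}da$ with $m\in C_c^\infty$, and put $q(\chi,f)=\int m(a)q(\chi,a)da$. On a long ring these operators are defined arc by arc, and $q(1,a)=\sum_je^{ia\theta_j}$.

### C. Currents

For an operator $X$, define the form
$$\dot X(\varphi,\psi)=i\langle H_{\rm LL}\varphi,X\psi\rangle-i\langle\varphi,XH_{\rm LL}\psi\rangle .$$
Let $X=\sum_\alpha w_\alpha(y)K_\alpha(p)$ act on a finite sum $F$ of Bethe states. Let $\varphi$ be smooth on the closed sector and satisfy the contact condition $(p_{k+1}-p_k+ic)\varphi=0$ at $y_k=y_{k+1}$. Green's formula gives

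$$\begin{aligned}\dot X(\varphi,F)={}&\frac12\sum_{\alpha,k}\Big[\langle p_k\varphi,(\partial_kw_\alpha)K_\alpha F\rangle+\langle\varphi,(\partial_kw_\alpha)p_kK_\alpha F\rangle\Big]\\&+\frac12\sum_{\alpha,k}\int_{y_k=y_{k+1}}\bar\varphi\,w_\alpha K_\alpha\,(p_{k+1}-p_k+ic)F .\end{aligned} \tag{8}$$

The wall integral is over the remaining $N-1$ coordinates. Any part of the symbol that is symmetric in $p_k,p_{k+1}$ on the wall contributes nothing, because it produces an odd function. Hence $\dot q(\chi,f)=j(\chi',f)$, where

$$j(\chi,f)(\varphi,\psi)=\frac12\sum_k\langle p_k\varphi,\chi(y_k)f(p_k)\psi\rangle+\frac12\langle\varphi,q(\chi,\theta f)\psi\rangle . \tag{9}$$

For $f=e^{ia\theta}$, Lemma 2 bounds the first term by

$$C\|\chi\|_\infty\|E_J^{1/2}\varphi\|\,\|N_J\psi\|. \tag{10}$$

Integrating that term by parts gives

$$[2j(\chi,f)-2q(\chi,\theta f)+iq(\chi',f)](\varphi,F)=i\sum_k\int_{y_k=y_{k+1}}\bar\varphi\,\chi(y_k)[f(p_k)-f(p_{k+1})]F . \tag{11}$$

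In an invariant state, $\omega(j(\chi,f))=j_\omega(f)\int\chi$. This defines the current $j_\omega$ as a functional of $f$.

## IV. Generalised Gibbs States

### A. The variational principle

**Lemma 3.** *An invariant state has a positive measure $\rho_\omega$ such that $\omega(q(\chi,a))=\rho_\omega(e^{ia\theta})\int\chi$ and $\rho_\omega(\theta^2/2)\le e(\omega)$. Define*
$$\rho_s=\frac{1+\Phi*\rho}{2\pi},\qquad \mu[\rho]=\rho-\vartheta\rho_s\,d\theta .$$
*If $\omega=\int\sigma\,\nu(d\sigma)$ is the ergodic decomposition and $\|\cdot\|$ is the total variation norm, then*

$$\int\|\mu[\rho_\sigma]\|^2\nu(d\sigma)\le C\mathcal F_\varepsilon(\omega). \tag{12}$$

*The constant is uniform when $\varepsilon-\beta\theta^2/2$ is bounded in $\mathcal W$.*

*Proof.* Cap $\omega|_{(0,\ell)}$ and place it on a ring of length $R=\ell+2$. The measures $R^{-1}\langle\sum_j\delta_{\theta_j}\rangle$ have second moment at most $2e+o(1)$. By locality, their Fourier transforms converge to $\omega(q(1_{[0,1]},a))$. Their weak limit is $\rho_\omega$.

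By the finite-volume Gibbs inequality, $\mathcal F_\varepsilon\ge0$ follows once we show

$$\operatorname{tr}e^{-\sum_jh(\theta_j)}\le e^{RP+o(R)} . \tag{13}$$

By (6), the Bethe states with $\sum(1+\theta_j^2)>AR$ contribute at most $e^{(C-\beta A/12)R}$, which is negligible for large $A$. For the other states we use
$$\sum_jh(\theta_j)+RP=\sum_j\varepsilon(\theta_j)+\int\lambda\,dz .$$
The functions $z/R-\theta/2\pi$ lie in a set that is compact in the supremum norm and independent of $R$. So these states fall into $C_{A,\delta}$ classes, in each of which the parity of $N$ is fixed and $|z-z_*|\le\delta R$ for a representative $z_*$.

Since $z_*'\ge R/2\pi$, we have $|\theta_j-z_*^{-1}(I_j)|\le2\pi\delta$. The sum of $e^{-\sum h-RP}$ over one class is therefore at most
$$e^{C_A\delta R}\,e^{-\int\lambda\,dz_*}\prod_I\big(1+e^{-\varepsilon(z_*^{-1}(I))}\big)\le e^{C_A\delta R+\operatorname{Var}\lambda}.$$
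The last step compares a Riemann sum with its integral. Letting $\delta\to0$ proves (13).

Next take a real $f\in C_c^\infty$ with $|f|\le1$. Taylor's formula gives
$$0\le\mathcal F_{\varepsilon+f}\le\mathcal F_\varepsilon+\mu(f)+C(1+n)\|f\|_\infty^2 .$$
As $\|\mu\|\le C(1+n)$, optimising over $f$ yields $\|\mu\|^2\le C(1+n)\mathcal F_\varepsilon$. Also, (6) gives $\mathcal F_\varepsilon\ge n^2/C-C$. Using the first estimate for bounded $n$ and the second for large $n$, we obtain $\|\mu[\rho_\omega]\|^2\le C\mathcal F_\varepsilon(\omega)$.

Apply this to each part of a finite partition of the ergodic components, using that $\mathcal F_\varepsilon$ is affine. Since $\|\mu[\rho]\|^2$ is a countable supremum of affine functions of $\rho$, monotone convergence gives (12). ∎

### B. Uniqueness

For an invariant state $\Omega$ of two copies of the gas, with marginals $\omega'$ and $\omega''$, put
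$$\mathcal F^{(2)}_\varepsilon(\Omega)=\mathcal F_\varepsilon(\omega')+\mathcal F_\varepsilon(\omega'')+s(\omega')+s(\omega'')-s(\Omega).$$
This is non-negative by subadditivity.

**Lemma 4.** *Each of $\mathcal F_\varepsilon$ and $\mathcal F^{(2)}_\varepsilon$ has at most one zero.*

*Proof.* If $\mathcal F_\varepsilon$ has two zeros, their midpoint is a non-ergodic zero. There are then a bounded local observable $A$ and a number $\alpha$ such that both $\{\sigma(A)<\alpha\}$ and $\{\sigma(A)>\alpha\}$ have positive $\nu$-measure. The corresponding conditional states $\omega_-$ and $\omega_+$ are zeros, because $\mathcal F_\varepsilon$ is affine and non-negative. Measuring the average of $A$ over a long interval distinguishes them with probability tending to one.

Fix an integer $r$. For $1\le i\le r$, place a capped segment of $\omega_-$ of length $i\ell$ next to a capped segment of $\omega_+$ of length $(r+1-i)\ell$. Call this state $\gamma_i$. Its total length is $R=(r+1)\ell+4$. Measurements in $r+1$ fixed disjoint windows identify $i$ as $\ell\to\infty$. By Holevo's bound, $\bar\gamma=r^{-1}\sum\gamma_i$ satisfies
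$$S(\bar\gamma)\ge r^{-1}\sum_iS(\gamma_i)+\log r-o(1).$$

Tile the line with independent copies of $\bar\gamma$ and average over translations, obtaining an invariant state $\tilde\omega$ with $s(\tilde\omega)\ge S(\bar\gamma)/R$. Each segment has entropy at least its uncapped length times $s(\omega_\pm)$, and the caps cost bounded energy.

By Lemma 2, the junctions in one period change the charge $q(\cdot,a)$ by at most $C(1+|a|)^2$. Indeed, they affect $O(1+|a|)$ unit cells, each contributing $O(1+|a|)$. Since $h-\beta\theta^2/2\in\mathcal W$, we conclude that
$$R\,\mathcal F_\varepsilon(\tilde\omega)\le C-\log r+o(1),$$
with $C$ independent of $r$ and $\ell$. This is negative for large $r$, a contradiction. Capping both copies gives the same proof for $\mathcal F^{(2)}_\varepsilon$. ∎

## V. Currents in Stationary States

### A. A bilocal identity

Fix $f\in\mathcal D$ with frequencies in $(0,a_0)$. Choose $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Choose a smooth non-increasing $\eta$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. For integers $\ell>a_0+2$, set

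$$K_\ell(\theta,\alpha)=2[f(\theta)-f(\alpha)]\int_0^\ell e^{-cb+ib(\alpha-\theta)}db,$$
$$O_\ell=\frac1\ell\sum_{k<l}\chi(y_k/\ell)\,\eta(y_l/\ell)\,K_\ell(p_k,p_l).$$

The kernel is chosen so that

$$(\alpha-\theta+ic)K_\ell=2i[f(\theta)-f(\alpha)]\big(1-e^{-c\ell+i\ell(\alpha-\theta)}\big). \tag{14}$$

Integration by parts in $b$ shows that $K_\ell$, $\theta K_\ell$ and $\alpha K_\ell$ are superpositions of $e^{i(a\theta+b\alpha)}$ with $-\ell\le a\le a_0$ and $0\le b\le\ell+a_0$. The superposing measures converge as $\ell\to\infty$, in total variation with any polynomial weight. It will thus suffice to treat fixed $(a,b)$, with bounds polynomial in $d=1+|a|+b$.

Split the sum according to the unit cell $[i,i+1)$ containing $y_k$. It then has two parts.

* The *far part*, $y_l>i+1+a_0$, is a tensor product of two charges on disjoint intervals.
* The *near part*, $y_l\le i+1+a_0$, acts in an interval $J_i$ of length $O(d)$. For each $k$, the sum over $l$ is bounded by $CN_{J_i}^{3/2}$. To see this, apply Lemma 2(b) to the variables to the right of $y_k$, which is allowed because $b\ge0$, and then use the bound on $t_k(a)$.

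To make $O_\ell$ bounded, put
$$X_\ell=\zeta O_\ell,\qquad \zeta=\zeta_0\Big(\ell^{-1}\sum_k\xi(y_k/\ell)\Big).$$
The functions $\xi$ and $\zeta_0$ are smooth and take values in $[0,1]$. We take $\xi=1$ on $[-1,5]$, with support in $(-2,6)$. We take $\zeta_0=1$ on $[0,\Lambda]$ and $\zeta_0=0$ beyond $\Lambda+1$.

On the $k$-th wall, only the pair $(k,k+1)$ contributes to (8), since the other pairs sum to a symmetric symbol. With $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$, equations (11) and (14) give

$$\begin{aligned}\dot X_\ell(\varphi,\psi)={}&[2j(\chi_\ell,f)-2q(\chi_\ell,\theta f)+iq(\chi_\ell',f)](\zeta\varphi,\psi)\\&+B_\ell+\mathcal R_\ell+i\langle[\zeta,H_{\rm LL}]\varphi,O_\ell\psi\rangle .\end{aligned} \tag{15}$$

Here $B_\ell$ is the first line of (8) for $O_\ell$, evaluated at $(\zeta\varphi,\psi)$. The remainder $\mathcal R_\ell$ is the wall term arising from the exponential in (14).

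In $\mathcal R_\ell$, the coincident coordinates $(y,y)$ are moved to $(y-\ell+a,y+\ell)$ or $(y-\ell,y+\ell+a)$, with $0<a<a_0$. Cauchy-Schwarz in $a$ converts the squared wall norm of the shifted function into a volume integral. Apply Lemma 2(a) to the coordinate moved right and its successors, and then to the coordinate moved left and its predecessors. This bounds the integral by $CN^2\|\psi\|^2$, where $N\le(\Lambda+1)\ell$ is the number of particles in $[-\ell,5\ell]$. The wall norm of $\varphi$ is controlled by its interaction energy. Therefore

$$|\mathcal R_\ell|\le C\ell^2e^{-c\ell}\|E_{[0,\ell]}^{1/2}\varphi\|\,\|\psi\| . \tag{16}$$

We also use the multipliers
$$M_{\ell'}=\tilde\zeta\prod_{i=1}^r\frac1{\ell'}\,q\big(\chi(\cdot/\ell'-2i),f_i\big),\qquad f_i\in\mathcal D .$$
The cutoff $\tilde\zeta$ has the same form as $\zeta$ at scale $\ell'$, with $\xi$ replaced by a function $\tilde\xi$ that equals $1$ on $[1,2r+2]$ and has compact support in $(0,\infty)$. For large $\ell'$ the charges act on disjoint intervals, and $M_{\ell'}$ acts away from $X_\ell$. By Lemma 2(b), $M_{\ell'}$ is bounded uniformly in $\ell'$.

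Let $\mathcal X$ consist of all $X_\ell$, all such products $X_\ell M_{\ell'}$, and their mirror images. We take integer parameters and countable dense sets of test functions, so $\mathcal X$ is countable. By (8), (15) and the bounds above, each $X\in\mathcal X$ has an interval $J$ on which $\dot X$ acts, with

$$|\dot X(\varphi,\psi)|\le C_X\|(1+E_J)^{1/2}\varphi\|\,\|\psi\| . \tag{17}$$

We call an invariant state *stationary* if $\omega(\dot X)=0$ for all $X\in\mathcal X$.

### B. The equation of state

**Lemma 5.** *If $\omega=\int\sigma\,\nu(d\sigma)$ is stationary, then*
$$j_\omega=\int v[\rho_\sigma]\,\rho_\sigma\,\nu(d\sigma),$$
*where $v[\rho]$ is the unique solution of (2) with $v-\theta$ bounded.*

*Proof. Step 1: conditioning on $\rho$.* We represent local restrictions of $\omega$ by a purifying vector $\psi$. Since $\xi'^2\le C\xi$, we have $|\nabla\zeta|^2\le C\ell^{-3}$. Also $|\Delta\zeta|\le C\ell^{-3}(1+N_{[-2\ell,6\ell]})$. The energy in this interval is $O(\ell)$, so

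$$\|[\zeta,H_{\rm LL}]\psi\|\le C/\ell , \tag{18}$$

and likewise for $\tilde\zeta$.

Fix $X=X_\ell$. Formula (8) gives the Leibniz rule for $XM_{\ell'}$. By (9), (10) and (18), the terms in which $M_{\ell'}$ is differentiated are $O(1/\ell')$. Stationarity and the mean ergodic theorem then give
$$\int\sigma(\dot X)\,\zeta_0\Big(n(\sigma)\int\tilde\xi\Big)\prod_i\rho_\sigma(f_i)\,\nu(d\sigma)=0 .$$
On sets of bounded mass, these polynomials form an algebra of bounded functions that determines $\rho$. Hence the conditional expectation of $\sigma(\dot X)$ given $\rho_\sigma$ vanishes.

We may therefore assume that all ergodic components of $\omega$ have the same $\rho$, and that $\omega(\dot X_\ell)=0$ for all $X_\ell$ and their mirror images. Spatial averages of charges now converge in mean square to constants.

*Step 2: the error terms.* Take $\Lambda>8n(\omega)$ and let $\ell\to\infty$ in (15), with $\varphi=\psi$. Define
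$$\Pi=1\{N_{[-\ell,5\ell]}\le(\Lambda+1)\ell\},\qquad \Pi'=1\{N_{[-2\ell,6\ell]}\ge\Lambda\ell\}.$$
Both commute with the shifts in $O_\ell$. The cutoff $\zeta$ and its derivatives are supported in $\Pi$. The function $1-\zeta$ and the derivatives of $\zeta$ are supported in $\Pi'$.

We have $\omega(\Pi')\to0$ and $\omega(N_J^2)<\infty$. Dominated convergence gives, uniformly in $i$,

$$\|\Pi'N_{J_i}\psi\|\to0,\qquad \ell^{-1}\|\Pi N_{J_i}^2\psi\|\to0 , \tag{19}$$

and both quantities are at most $Cd$.

By (18), the last term of (15) is at most $C\ell^{-1}\|\Pi\Pi'O_\ell\psi\|$. The far part contributes at most $C\ell^{-1}\sum_i\|\Pi'N_{J_i}\psi\|$. For the near part, test against a unit vector $\varphi$:
$$\ell^{-2}\sum_i\|\Pi N_{J_i}^{1/2}\varphi\|\,\|\Pi N_{J_i}^2\psi\|\le Cd^{1/2}\ell^{-1}\max_i\|\Pi N_{J_i}^2\psi\| .$$
Here we used $\Pi\sum_iN_{J_i}\le Cd\ell$. Both contributions vanish by (19).

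The kinetic energy of $\zeta\psi$ in each unit cell is bounded. Hence the near part of $B_\ell$ is also at most $Cd^{1/2}\ell^{-1}\max_i\|\Pi N_{J_i}^2\psi\|$, and it vanishes. Finally, $\mathcal R_\ell\to0$ by (16).

*Step 3: the main terms.* The far part of $B_\ell$ is an average over cells of a local current or charge, tensored with a spatial average of a charge. That spatial average is bounded on $\Pi$ and converges in mean square, uniformly in the cell. By (10) and the uniform integrability of $N_{J_i}^2$, we may replace it by its limit. By (19), we may replace $\zeta$ by $1$.

Write $j=j_\omega$. Since $\int\chi'(x)\int_x^\infty\eta\,dx'\,dx=1$ and $\int\eta'=-1$,
$$B_\ell\to(j\otimes\rho-\rho\otimes j)(K_\infty).$$
Now $K_\infty(\theta,\alpha)-K_\infty(\alpha,\theta)=2[f(\theta)-f(\alpha)]\Phi(\theta-\alpha)$. The first line of (15) tends to $2j(f)-2\rho(\theta f)$. Thus the distribution
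$$j\,(1+\Phi*\rho)-\rho\,(\theta+\Phi*j)$$
annihilates every $f$ with positive frequencies. The mirror operators give the same conclusion for negative frequencies.

By (9) and (10), the Fourier transform of $j$ is a polynomially bounded function. The Fourier transform of the displayed distribution is therefore a function too, and so the distribution is zero. Moreover, $\Phi*j$ is bounded and continuous. Hence $j=v\rho$ with
$$v=\frac{\theta+\Phi*j}{1+\Phi*\rho},$$
which is (2). The function $v-\theta$ is bounded because $\rho$ has a finite first moment.

Uniqueness follows from a maximum principle, which we will use again. For bounded $w$,

$$w(1+\Phi*\rho)=\Phi*(w\rho)+g\quad\Longrightarrow\quad\|w\|_\infty\le\|g\|_\infty . \tag{20}$$

Indeed, $|w|\le(\|w\|_\infty\Phi*\rho+\|g\|_\infty)/(1+\Phi*\rho)$, and $\Phi*\rho$ is bounded. ∎

By uniqueness, $v$ is real. Integrating (2) against $\rho$ and against $v\rho$ gives

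$$\rho(v)=\rho(\theta),\qquad\rho(v^2)\le\rho(\theta^2). \tag{21}$$

## VI. Proof of Local Equilibrium

### A. Limit profiles

Approximate $U$ by a step function, and fill the ring with long capped copies of the homogeneous Gibbs states in (B3). The Gibbs variational principle gives $\liminf L^{-1}\log Z_L\ge\int P|_{t=0}\,dx$. The hypothesis on $\Gamma_L$ therefore implies

$$\limsup L^{-1}[\beta\langle H_U\rangle-S(\Gamma_L)]\le-\int P|_{t=0}\,dx . \tag{22}$$

Together with (6) and energy conservation, this gives $\langle H_{\rm LL}\rangle\le CL$ at all times.

Fix $t_*\ge0$. Pass to a subsequence along which the conserved quantities $\langle H_V\rangle/L$ and $S/L$ converge, to $E_0$ and $S_0$. Since $E_J$ has compact resolvent, we may also assume that $\gamma^L_{x,t}(A)$ converges weakly to $\omega_{x,t}(A)$ for every bounded local $A$. We require this as functions of $(x,t)$, and separately as functions of $x$ at $t=0$ and $t=t_*$.

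A fixed microscopic translation changes $x$ by $O(1/L)$, so almost every $\omega_{x,t}$ is an invariant state. Any form satisfying (17) passes to the limit, because it equals $(1+E_J)^{1/2}Y(1+E_J)^{1/2}$ with $Y$ compact. This includes the charges.

Lower semicontinuity of the energy and subadditivity of the entropy give

$$D(t):=E_0-\int[e+Vn](\omega_{x,t})dx\ge0,\qquad\int s(\omega_{x,t})dx\ge S_0 , \tag{23}$$

for almost every $t$ and at $t=0,t_*$. For the second inequality, divide the ring into blocks of length $\ell$ and average over their position. The functional $S-\delta\langle E_{[0,\ell]}\rangle$ is concave, upper semicontinuous and bounded above. Take $L\to\infty$, then $\delta\to0$, then $\ell\to\infty$.

For $X\in\mathcal X$, the commutator with the trap is $O(1/L)$, because $X$ moves a bounded number of particles within a bounded interval. Thus
$$\gamma^L_{x,t}(\dot X)=L^{-1}\partial_t\gamma^L_{x,t}(X)+O(1/L).$$
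It follows that $\omega_{x,t}$ is stationary for almost every $(x,t)$. Here and below, the time-integrated Heisenberg equation extends from finite Bethe sums to finite-energy states by density.

### B. The balance law

Write $\rho_{x,t}$ and $j_{x,t}$ for the rapidity distribution and current of $\omega_{x,t}$. For $u=h-\beta(\theta^2/2+V)$, we claim that

$$\Big[\int\rho_{x,\tau}(u)dx\Big]_0^t\le\int_0^t\!\!\int\big[\rho_{x,\tau}(\partial_\tau u-V'\partial_\theta u)+j_{x,\tau}(\partial_xu)\big]dx\,d\tau+C\int_0^tD\,d\tau \tag{24}$$

for almost every $t$ and at $t_*$.

First consider a real test function $u=\int m(x,a,t)e^{ia\theta}da$, with $m$ smooth and compactly supported in $a$. Apply the Heisenberg equation to $L^{-1}\int q(m(\cdot/L,a,t),a)\,da$. The Hamiltonian $H_{\rm LL}$ produces the current (9).

For the trap, note that multiplication by $\sum y_j$ preserves $\mathcal B_m$. Hence $[\sum y_j,t_k(a)]=-at_k(a)$. Linearising $V$ near each unit cell produces $-V'\partial_\theta u$. The total remainder is at most $CL^{-2}\sum_i\langle N_{J_i}^2\rangle=O(1/L)$, where $J_i$ is the $i$-th cell enlarged by the range of $a$.

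Every term now passes to the limit, except possibly the first term of (9). That term converges on $\{N_J\le n_0\}$, where it satisfies (17). On the complement, (6) and (10) bound it by
$$C|J|^{1/2}\big\langle(E_J+|J|)1\{N_J>n_0\}\big\rangle,\qquad |J|=1+|a| .$$

Let $\mathfrak D$ be a weak limit of $[\gamma^L_{x,t}(E_{[0,1]})-e(\omega_{x,t})]dx\,dt$. It is a non-negative measure with time marginal $D(t)dt$. As $L\to\infty$ and then $n_0\to\infty$, the last display is bounded, as a measure, by $C|J|^{3/2}\mathfrak D$. This proves (24) for such test functions, with a constant proportional to $\sup\|\partial_xu\|_{\mathcal W}$.

For the stated $u$, multiply by $f(\delta\theta)$ with $f\in\mathcal D$ and $f(0)=1$, and convolve in $\theta$ with an approximate identity in $\mathcal D$. By Lemma 1, the $\mathcal W$-norm of $\partial_xu$ stays bounded. The approximants and their $x$- and $\theta$-derivatives are uniformly bounded, and their time derivatives are $O(1+|\theta|)$. Lemma 5 and (21) bound the total variation of $j_{x,t}$ by $C(n+e)$. Dominated convergence gives (24).

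### C. The entropy estimate

Define
$$\mathcal H(t)=\beta E_0-S_0+\int[\rho_{x,t}(u)+P]dx .$$
By (4), this is a sum of three non-negative terms:

$$\mathcal H(t)=\int\mathcal F_\varepsilon(\omega_{x,t})dx+\beta D(t)+\Big(\int s(\omega_{x,t})dx-S_0\Big). \tag{25}$$

Since $u|_{t=0}=\beta(U-V)$, inequality (22) gives $\mathcal H(0)\le0$.

We insert Lemma 5 into (24). Consider one value of $\rho=\rho_\sigma$, and put $v=v[\rho]$ and $j=v\rho$. By (21), $u$ may be replaced by $h$ in the integrand. Use $h=\varepsilon+T\lambda$ and $\theta+\Phi*j=2\pi v\rho_s$. With $\mathsf D_v=\partial_t+v\partial_x-V'\partial_\theta$, we find
$$\rho(\mathsf D_vh)+\partial_tP=\rho(\mathsf D_v\varepsilon)+\int\rho_s\,\mathsf D_v\lambda\,d\theta-\partial_x\int\frac{\theta\lambda}{2\pi}d\theta .$$
The last term does not depend on $\rho$ and integrates to zero over $x$. We have $\mathsf D_v\lambda=-\vartheta\mathsf D_v\varepsilon$, and (3) gives $\mathsf D_v\varepsilon=(v-v^{\rm eff})\partial_x\varepsilon$. The other two terms therefore equal

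$$\int(v-v^{\rm eff})\,\partial_x\varepsilon\;d\mu[\rho]. \tag{26}$$

This expression is of second order in $\mu$. First, $\rho-\rho_p=\mu+\vartheta T(\rho-\rho_p)$, so

$$\|\rho-\rho_p\|\le\frac{\|\mu\|}{1-\sup\vartheta}. \tag{27}$$

Second, $w=v-v^{\rm eff}$ satisfies the equation in (20) with
$$g(\theta)=\int\Phi(\theta-\alpha)[v^{\rm eff}(\alpha)-v^{\rm eff}(\theta)]\,(\rho-\rho_p)(d\alpha).$$
The kernel here is bounded, by Lemma 1. Hence $\|v-v^{\rm eff}\|_\infty\le C\|\mu\|$, and (26) is at most $C\|\mu\|^2$.

Equations (12), (24) and (25) now give $\mathcal H(t)\le C\int_0^t\mathcal H$. By Grönwall's inequality, $\mathcal H(t_*)=0$, so all three terms in (25) vanish at $t_*$.

Thus $\omega_{x,t_*}$ is a GGE for almost every $x$. It is unique by Lemma 4, and its rapidity distribution is $\rho_p$ by (12) and (27). In particular, it does not depend on the subsequence.

### D. From weak to strong convergence

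Weak convergence in $x$ would still allow microscopic oscillations. To exclude them, construct the limit profile $\Omega_x$ of $\gamma^L_{x,t_*}\otimes\gamma^L_{x,t_*}$ as in Section VI A. Both its marginals equal $\omega_x:=\omega_{x,t_*}$, and
$$\int s(\Omega_x)dx\ge2S_0=2\int s(\omega_x)dx .$$
Hence $\mathcal F^{(2)}_\varepsilon(\Omega_x)=0$ almost everywhere. The product $\omega_x\otimes\omega_x$ is also a zero, so Lemma 4 gives $\Omega_x=\omega_x\otimes\omega_x$.

For each bounded self-adjoint local $A$, both $\gamma^L_{x,t_*}(A)$ and its square therefore converge weakly, to $\omega_x(A)$ and $\omega_x(A)^2$. This implies convergence in $L^2(\mathbb T)$. So (5) holds after compression by any finite-rank spectral projection of $E_J$.

Finally, $D(t_*)=0$ gives
$$\int\gamma^L_{x,t_*}(1+E_J)dx\to\int\omega_x(1+E_J)dx .$$
The weighted density matrices in (5) are positive. Their integrated traces outside a large spectral projection are therefore small for all large $L$, and the Cauchy-Schwarz inequality controls the off-diagonal blocks. This proves (5). ∎

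## VII. Conclusion and Perspectives

A thermal Lieb-Liniger gas remains in local generalised Gibbs equilibrium after a trap quench, at all Euler times. Both the Schrödinger equation and Euler-scale GHD [4] conserve entropy. The fluid cells must therefore keep the largest entropy that their charges allow, and in one dimension only one state has that entropy. The absence of oscillations in (5) is consistent with the finding of Watson *et al.* [26] that thermal fluctuations wash out short-wavelength fringes.

The theorem concerns positive temperature and smooth traps on a ring. It gives no rate of convergence and does not reach the diffusive times at which a trapped gas is expected to thermalise. At zero temperature, the pseudo-energy used in the entropy estimate is singular, and a different argument is needed. Position-dependent interactions [27] also remain open, since their force term involves currents of higher flows that Lemma 5 does not determine.
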